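# Oblique Reflection in Convex Polyhedra: RBM versus SRBM

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when Brownian motion in a convex polyhedron, reflected in a constant oblique direction on each facet, exists and is unique in law. The dimension is arbitrary. Each face $F$ carries an exponent $\alpha_F\ge0$, given by a principal eigenvalue of the cone transversal to $F$.

Under a transversality assumption that is generic for simple polyhedra, the reflected Brownian motion (RBM) exists if and only if all exponents are below $2$, and it is then unique. This extends the theorem of Varadhan and Williams from the wedge to every dimension.

For semimartingale reflected Brownian motion (SRBM), we give a necessary and sufficient condition for existence and uniqueness in every convex polyhedron, with threshold $1$ in place of $2$. This settles the non-simple case left open by the theorem of Dai and Williams. Examples show that their condition is not necessary, that existence can depend on the covariance, and that an SRBM need not be unique in law.

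## 1 Introduction

The classical model of oblique reflection is a Brownian motion in a planar wedge of angle $\xi$. On each side it is pushed at a constant angle $\theta_1$ or $\theta_2$ from the normal, counted positive toward the corner. Its behavior depends on the single number $\alpha=(\theta_1+\theta_2)/\xi$. Varadhan and Williams [18] proved that the corner is reached exactly when $\alpha>0$. They also proved that a process spending no time at the corner exists exactly when $\alpha<2$, and that it is unique. Williams [19] showed that this process is a semimartingale exactly when $\alpha<1$.

In higher dimensions, the semimartingale case is understood for simple polyhedra, in which each face of codimension $k$ lies on exactly $k$ facets. There the completely-$\mathcal S$ condition is necessary [14] and sufficient [17, 7]. Two problems have remained open:

- For non-simple polyhedra, the conditions of Dai and Williams [7] are only known to be sufficient.
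- Without the semimartingale property there is no general existence and uniqueness theorem, even in the three-dimensional orthant; see the discussions in [20, 10].

**Our work.** We attach an exponent $\alpha_F$ to each face, by induction on the codimension. Under a transversality assumption, the RBM exists exactly when every $\alpha_F<2$, and it is then unique (Theorem 8). For the SRBM we obtain a necessary and sufficient condition with no assumption on the polyhedron or the directions (Theorem 9). A verification theorem bounds the exponents by test functions (Theorem 5) and gives explicit answers in several families (Section 5).

A similar structure appears in the fuel follower game of Guo and Xu [8]. They describe $N$ interacting players by a Skorokhod problem on a polyhedral cylinder. Each facet has its own pusher, and no two push at once. The cylinder is handled by localization, and inadmissible states are left by jumps. A passive player's value has zero derivative along the pushes of the others.

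We localize at every face, since a polyhedron is a cylinder over a cone near each of its faces. We first solve the problem in which only one facet pushes at a time. We then decide whether simultaneous pushes can change the solution. No theorem of [8] is used.

**Our contribution.** The proofs in [17, 7] rest on a deterministic bound for the oscillation of the pushing process, which goes back to [4]. That bound is unavailable in the cases treated here. We replace it with an occupation estimate near the vertex of a cone (Proposition 4). The estimate holds for arbitrary directions and is sharp enough to give necessity as well as sufficiency.

To our knowledge, Theorems 8 and 9 are the first necessary and sufficient conditions for the two problems above. The exponents do not have a closed form in general. Section 5.1 shows that no criterion involving only the polyhedron and the directions can replace them. We do not address pathwise uniqueness, which can fail even in the quadrant [2].

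**Related work on SRBMs.** Induction on the dimension and the use of the Krein–Rutman theorem at the vertex are taken from Taylor and Williams [17] and Dai and Williams [7]; see also Bass and Pardoux [3]. Reiman and Williams [14] proved that an SRBM in an orthant does not push at the edges. Costantini and Kurtz [6] obtain sufficient conditions for uniqueness in curved domains with a singular point. Quadratic test functions like those of Section 5 were used by Sarantsev [15] to study whether corners are reached.

**Related work on reflection without the semimartingale property.** Kwon and Williams [11] found the threshold $2$ for cones that are smooth away from the vertex. The approximation by jumps from the vertex is due to [18]. Our definition of an RBM adapts the extended Skorokhod problem of Ramanan [13], who constructed non-semimartingale reflections for special data in higher dimensions. Lakner, Reed and Zwart [12] relate that formulation to the wedge, and Kang and Ramanan [10] relate it to the submartingale problem.

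## 2 Reflected Brownian Motion in a Polyhedron

### 2.1 Preliminary: Faces and Cones

Let
$$G=\{x\in\mathbb R^N:\ n_i\cdot x\ge b_i,\ i\in I\}$$
have nonempty interior, where $I$ is finite and no inequality is redundant. The facets are $F_i=G\cap\{n_i\cdot x=b_i\}$, and $F_i^\circ$ is the set of points of $F_i$ that lie on no other facet. Each facet has a direction $d_i$ with $n_i\cdot d_i>0$.

A *face* is a nonempty intersection of facets. For a face $F$, with relative interior $\operatorname{ri}F$, put
$$I(F)=\{i:F\subset F_i\},\qquad V_F=\{v:n_i\cdot v=0,\ i\in I(F)\},\qquad T_F=\{v:n_i\cdot v\ge0,\ i\in I(F)\}.$$
Let $\pi_F$ be the orthogonal projection onto $V_F^\perp$. Then $T_F$ is a cylinder over the pointed cone $\mathcal C_F=\pi_FT_F$. Near a point $z\in\operatorname{ri}F$, the set $G$ coincides with $z+T_F$.

The Brownian motion may have any positive definite covariance $\Gamma$. After a linear change of variables we take $\Gamma$ to be the identity, except in Section 5. By Girsanov's theorem, a constant drift does not affect existence or uniqueness.

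### 2.2 The Reflection Problems

When the pushing has infinite variation, we need the following assumption.

**A1:** Each face $F$ is given a linear subspace $D_F$ such that $D_{F_i}=\mathbb Rd_i$, $D_F\supset D_{F'}$ whenever $F\subset F'$, and $D_F\oplus V_F=\mathbb R^N$.

Put $D(x)=D_F$ on $\operatorname{ri}F$, and $D(x)=\{0\}$ in the interior of $G$. Assumption A1 can always be met in the plane. For a simple polyhedron, it holds with $D_F=\operatorname{span}\{d_i:i\in I(F)\}$ whenever the matrices $(n_i\cdot d_j)_{i,j\in I(F)}$ are nonsingular. For an orthant, this says that the reflection matrix has no vanishing principal minor.

**Definition 1.** On a filtered probability space, let $W$ be a Brownian motion with respect to the filtration, with $W_0=0$. Let $X=x+W+Y$ be continuous, adapted and $G$-valued, with $X_0=x$.

(a) Under A1, $X$ is an *RBM* if almost surely it spends zero time on $\partial G$ and
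$$Y_t-Y_s\in\sum_{s\le u\le t}D(X_u)\qquad\text{for all }s<t.$$

(b) $X$ is an *SRBM* if $Y=\sum_id_iL^i$, where each $L^i$ is continuous, adapted and nondecreasing, $L^i_0=0$, and $dL^i$ is carried by $\{t:X_t\in F_i\}$.

(c) An SRBM is *proper* if each $dL^i$ is carried by $\{t:X_t\in F_i^\circ\}$.

The occupation times formula, applied to $n_i\cdot X$, shows that an SRBM spends zero time on $\partial G$. Under A1, every SRBM is therefore an RBM.

This section treats two problems in parallel.

- **Problem (R):** find an RBM. Here $Z=(X,W,Y)$ and $\kappa_*=2$.
- **Problem (P):** find a proper SRBM. Here $Z=(X,W,L)$ and $\kappa_*=1$.

A polyhedron is *regular* for a problem if a solution exists from every point, the law of $Z$ is unique, and this law is weakly continuous in the starting point. Solutions on a regular polyhedron form a strong Markov family.

The pair $(A,\kappa)$ denotes either $(t,2)$ or, in Problem (P), $(\sum_iL^i_t,1)$. Thus $A$ scales as length to the power $\kappa$.

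### 2.3 Reduction to Cones

The cylinder $T_F$ inherits the reflection data of the faces containing $F$. The cone $\mathcal C_F$ is given the projections of these data, which again satisfy A1 in Problem (R).

**Lemma 2 (Cylinders).** *A solution on $T_F$ projects to a solution on $\mathcal C_F$. If $\mathcal C_F$ is regular, then so is $T_F$.*

*Proof.* The first claim is immediate. The process $Y$ is recovered from the projected solution as $(\pi_F|_{D_F})^{-1}\pi_FY$ in (R), and as $\sum_id_iL^i$ in (P). Conversely, these formulas turn a solution on $\mathcal C_F$ and an independent Brownian motion in $V_F$ into a solution on $T_F$.

It remains to show that $W''=W-\pi_FW$ is always independent of the projected solution. Let $g$ be a deterministic $V_F$-valued step function with compact support. Change the measure by the density $\exp(\int g\cdot dW''-\frac12\int|g|^2dt)$. The process $\pi_FW$ remains a Brownian motion, so the projected solution remains a solution and keeps its law. These densities are total in $L^2(\sigma(W''))$, and independence follows. ∎

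**Lemma 3 (Localization).** *Let $U$ be relatively open in $G$. Suppose that $\mathcal C_F$ is regular whenever $\operatorname{ri}F$ meets $U$.*

(a) *From each $x\in U$ there is a solution up to $\zeta$, the supremum of the exit times from compact subsets of $U$. Its law $\mathbb P_x$ is unique. A solution that is in $U$ at a stopping time $\sigma$ follows $\mathbb P_{X_\sigma}$ until it leaves $U$. A solution given only up to a stopping time can be continued in this way.*

(b) *For compact $K\subset U$ and $\eta>0$,*
$$\lim_{h\downarrow0}\ \sup_{x\in K}\mathbb P_x\Big(\zeta\le h\ \text{ or }\ \sup_{s\le h}|Z_s-Z_0|>\eta\Big)=0.$$

(c) *Let $O\subset U$ be relatively open, with $O\cap\operatorname{int}G$ connected. Let $K\subset O$ be compact, and let $B\subset O\cap\operatorname{int}G$ be a closed ball. There are $c,M>0$ such that, from every $x\in K$, with probability at least $c$ the process hits $B$ before leaving $O$ and before any of the functionals $A$ exceeds $M$.*

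(d) *Call a bounded Borel function $h$ harmonic on a relatively open set $O\subset U$ if $h(X)$ is a martingale up to the exit from each compact subset of $O$. The harmonic functions with $|h|\le1$ are equicontinuous on $O$.*

(e) *Suppose that processes $Z^n$ follow the laws $\mathbb P_x$ while in $U$, and converge in law to a continuous process $Z$. Then $Z$ satisfies the pathwise conditions of Definition 1 on every compact time interval during which $X$ stays in $U$.*

(f) *If $U=G$, then $G$ is regular.*

The proof is in Appendix A. The lemma applies in particular with $\mathcal C_F$ in place of $G$.

### 2.4 The Exponent of a Cone

Fix a face $F$, of codimension at least two in Problem (P). In Sections 2.4 and 2.5 we make the induction hypothesis
$$\mathcal C_{F'}\text{ is regular for every face }F'\supsetneq F.\tag{H}$$
Write $\mathcal C=\mathcal C_F$, $\Sigma=\mathcal C\cap\{|x|=1\}$ and $\tau_r=\inf\{t:|X_t|=r\}$. Lemma 3 with $U=\mathcal C\setminus\{0\}$ gives laws $\mathbb P_x$ and a lifetime $\zeta$. By uniqueness, these laws obey Brownian scaling.

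A *dyadic* number is an integer power of $2$. Constants $c,C$, and those implicit in $\asymp$, depend only on the data.

**Proposition 4.** *There are $\alpha\ge0$, a continuous $\varphi>0$ on $\Sigma$, and a probability measure $\nu$ on $\Sigma$ with the following properties.*

(a) *For every bounded Borel $f$, uniformly in $y\in\Sigma$,*
$$2^{n\alpha}\,\mathbb E_y\big[f(2^{-n}X_{\tau_{2^n}});\ \tau_{2^n}<\zeta\big]\longrightarrow\nu(f)\varphi(y).\tag{2.1}$$
*In particular, if $r/|y|\ge1$ is dyadic, then*
$$\mathbb P_y(\tau_r<\zeta)\asymp(|y|/r)^\alpha.\tag{2.2}$$

(b) *If $\alpha=0$, then $\zeta=\infty$ almost surely. If $\alpha>0$, then almost surely $\zeta<\infty$ and $Z$ extends continuously to time $\zeta$, with $X_\zeta=0$.*

(c) *For $0<|x|\le R$ and $0<\delta\le R$,*
$$\mathbb E_x\int_0^{\tau_R\wedge\zeta}\mathbf 1_{\{|X|\le\delta\}}\,dA\le C\delta^\kappa\big(1+\log(R/\delta)\big).\tag{2.3}$$

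(d) *For dyadic $\varepsilon<\delta$ and $|y|=\varepsilon$,*
$$\mathbb E_yA_{\tau_\delta\wedge\zeta}\asymp\varepsilon^\alpha\sum_{\varepsilon\le s<\delta,\ s\text{ dyadic}}s^{\kappa-\alpha}.\tag{2.4}$$

The proof is in Appendix B. We define $\alpha_F=\alpha$. Thus $\alpha_F$ is defined once the faces strictly containing $F$ have regular cones, and all conditions on exponents are checked in order of increasing codimension.

**Remark 4.1.** The number $2^{-\alpha}$ is the principal eigenvalue of the operator that carries the process from radius $1$ to radius $2$. In a wedge, $\alpha_F$ is the positive part of the Varadhan–Williams parameter.

The exponent can be bounded without constructing the process.

**Theorem 5 (Verification theorem).** *In Problem (P), let $\psi$ be positive and $C^2$ on $\mathcal C\setminus\{0\}$, and homogeneous of degree $\beta>0$.*

(i) *If $\Delta\psi\ge0$, and $\pi_Fd_i\cdot\nabla\psi\ge0$ on the $i$th facet for each $i\in I(F)$, then $\alpha_F\le\beta$.*

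(ii) *If all these inequalities are reversed, then $\alpha_F\ge\beta$.*

*Proof.* In case (i), Itô's formula shows that $\psi(X)$ is a bounded submartingale up to $\tau_r\wedge\zeta$. This time is finite by (2.3), and $\psi(X)$ tends to $0$ at $\zeta$. For $y\in\Sigma$ and dyadic $r\ge1$, (2.2) gives
$$\psi(y)\le\mathbb E_y[\psi(X_{\tau_r});\tau_r<\zeta]\asymp r^{\beta-\alpha}.$$
Letting $r\to\infty$ gives $\alpha\le\beta$. In case (ii) the inequality is reversed. ∎

### 2.5 Extension to the Vertex

An *extension* is an adapted process in $\mathcal C$, defined up to a stopping time $S$, that follows the laws $\mathbb P_x$ whenever it is away from the vertex. For an extension, $A$ counts only what accrues away from the vertex.

We use two kinds of extension. Let $\varepsilon\le\frac12$ be dyadic.

- *Continuous extensions*, such as solutions. Let $\gamma_0$ be the first visit to $0$. Let $\sigma_j$ be the first time after $\gamma_{j-1}$ at which $|X|=\varepsilon$, and let $\gamma_j$ be the next visit to $0$.
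- *The jump process $X^\varepsilon$.* On reaching $0$, it jumps at once to $\varepsilon e$, for a fixed $e\in\Sigma$. Here the $\sigma_j$ are the jump times.

In both cases put $H_\varepsilon(S)=\#\{j:\sigma_j<S\}$.

**Lemma 6.** (a) *If $\alpha<2$, then $\mathbb E\,H_\varepsilon(t\wedge S)\le C(1+t)\varepsilon^{-\alpha}$.*

(b) *If $\alpha\ge\kappa$, a continuous extension that starts at $0$ and has $A$ finite at finite times never leaves $0$.*

*Proof.* Consider the pieces of path from $\sigma_j<S$ until the next time at which the radius is $0$ or $1$. These pieces are disjoint, and at most one is unfinished at time $S$. Complete that piece using $\mathbb P_{X_S}$. By (2.3) with $\delta=R=1$, its remaining contribution to $A$ has mean at most $C$. Hence
$$\mathbb E\,H_\varepsilon(S)\cdot\inf_{|y|=\varepsilon}\mathbb E_yA_{\tau_1\wedge\zeta}\le\mathbb EA_S+C.\tag{2.5}$$

For (a), take $A_t=t$ and stop at $t\wedge S$. The infimum is at least $c\varepsilon^\alpha$ by (2.4). Stopping also at $\sigma_n$ and letting $n\to\infty$ shows that the jumps of $X^\varepsilon$ do not accumulate.

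For (b), decrease $S$ so that $A_S\le M$. For dyadic $r>\varepsilon$, the radius $r$ can be reached only during some interval $[\sigma_j,\gamma_j]$. By (2.2), (2.4) and (2.5),
$$\mathbb P(\tau_r<S)\le C(\varepsilon/r)^\alpha\,\mathbb E\,H_\varepsilon(S)\le\frac{Cr^{-\alpha}(M+C)}{\sum_{\varepsilon\le s<1}s^{\kappa-\alpha}}.$$
The sum over dyadic $s$ diverges as $\varepsilon\to0$, because $\alpha\ge\kappa$. Since $r$ and $M$ are arbitrary, (b) follows. ∎

**Theorem 7.** *Assume (H). If $\alpha<\kappa_*$, then $\mathcal C$ is regular. If $\alpha\ge\kappa_*$, no solution starts from the vertex, even up to a positive stopping time.*

*Proof.* A solution spends zero time at the vertex, so the second statement follows from Lemma 6(b). Assume from now on that $\alpha<\kappa_*$.

**Step 1: Occupation near the vertex.** Let $\varepsilon<\delta\le1\le R$, with $\varepsilon$ and $\delta$ dyadic. Split a path started from $|y|=\varepsilon$ at time $\tau_\delta$. Then (2.2)–(2.4) give
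$$\mathbb E_y\int_0^{\tau_R\wedge\zeta}\mathbf 1_{\{|X|\le\delta\}}\,dA\le C\varepsilon^\alpha\delta^{\kappa-\alpha}\big(1+\log(R/\delta)\big).$$
Sum over the pieces starting at the times $\sigma_j$, using Lemma 6(a). Bound the initial piece by (2.3). For $X^\varepsilon$ started from $|x|\le R$, this yields
$$\mathbb E\int_0^{t\wedge\tau_R}\mathbf 1_{\{|X|\le\delta\}}\,dA\le C(1+t)\,\delta^{\kappa-\alpha}\big(1+\log(R/\delta)\big).\tag{2.6}$$

The same bound holds for every solution. Indeed, $dA$ does not charge the times at the vertex, and as $\varepsilon\downarrow0$ the pieces exhaust all other times. The right side of (2.6) tends to $0$ with $\delta$.

**Step 2: Existence.** Let $x_n\to x$. Let $Z^n$ be either solutions from $x_n$, or jump processes from $x_n$ with $\varepsilon_n\to0$. We show that $(Z^n)$ is tight and that every limit is a solution from $x$.

To reach a large radius $R$, the process must move a distance $R/2$ after time $\tau_{R/2}$. Scaling and Lemma 3(b) therefore give $\sup_n\mathbb P(\tau_R\le t)\to0$ as $R\to\infty$.

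Take a stopping time $\sigma\le t\wedge\tau_R$, and let $\sigma'\ge\sigma$ be the first time at which $|X^n|\ge\delta$. Between $\sigma$ and $\sigma'$, the process $X^n$ moves by at most $2\delta$. In (P), the growth of $L^n$ during this interval is controlled by (2.6). After $\sigma'$, Lemma 3(b) applies with $K=\{\delta\le|x|\le R\}$. Thus $Z^n_{\sigma+h}-Z^n_\sigma\to0$ in probability as $h\to0$, uniformly in $\sigma$ and large $n$. The jumps have size $O(\varepsilon_n)$, so Aldous's criterion [1] gives tightness, with continuous limits.

In any limit, $W$ is a Brownian motion for the filtration of $Z$. By Lemma 3(e), the pathwise conditions hold away from the vertex. By (2.6) and lower semicontinuity, $dA$ does not charge the vertex.

In (R), nothing more is required, since $D(0)$ is the whole space. In (P), the total size of the jumps before time $t$ has mean $O(\varepsilon_n^{1-\alpha})$ by Lemma 6(a). This tends to $0$, so the limit satisfies $Y=\sum_i\pi_Fd_i\,L^i$. The limit is therefore a solution.

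**Step 3: Uniqueness.** For $\lambda>0$ and bounded continuous $f$, put
$$u_f(y)=\mathbb E_y\int_0^\zeta e^{-\lambda t}f(X_t)\,dt.$$
For dyadic $\varepsilon<\delta$ and $|y|=\varepsilon$, the Markov property and (2.4) give
$$\Big|u_f(y)-\mathbb E_y[u_f(X_{\tau_\delta});\tau_\delta<\zeta]\Big|\le2\|f\|_\infty\,\mathbb E_y[\tau_\delta\wedge\zeta]\le C\|f\|_\infty\varepsilon^\alpha\delta^{2-\alpha}.$$
Divide by $\varepsilon^\alpha\varphi(y/\varepsilon)$. By (2.1), the second term on the left then converges as $\varepsilon\to0$, uniformly in $y/\varepsilon$, to a constant depending on $\delta$. Since $\delta^{2-\alpha}$ is arbitrarily small, there is a number $c(f)$ such that
$$\frac{u_f(y)}{\varepsilon^\alpha\varphi(y/\varepsilon)}\longrightarrow c(f)\quad\text{uniformly over }|y|=\varepsilon.$$
Moreover $c(1)>0$, because
$$u_1(y)=\lambda^{-1}\mathbb E_y[1-e^{-\lambda\zeta}]\ge\mathbb P_y(\tau_1<\zeta)\inf_\Sigma u_1\ge c\varepsilon^\alpha.$$
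Hence $u_f/u_1\to c(f)/c(1)$ uniformly on small dyadic spheres.

Now take any solution from $0$. It spends zero time at $0$, so
$$\mathbb E\int_0^\infty e^{-\lambda t}f(X_t)\,dt=\lim_{\varepsilon\to0}\sum_j\mathbb E\big[e^{-\lambda\sigma_j}u_f(X_{\sigma_j})\big].$$
Comparison with $f=1$ shows that this equals $c(f)/(\lambda c(1))$. For a solution from $x\ne0$, the corresponding value is
$$u_f(x)+\mathbb E_x[e^{-\lambda\zeta}]\,\frac{c(f)}{\lambda c(1)}.$$
The one-dimensional distributions are thus the same for all solutions. The class of solutions is stable under conditioning, so the law of $X$ is unique [16, §6.2].

Finally, $X$ determines the rest of $Z$. Sum the increments of $X$ over the successive intervals on which its distance to $\partial\mathcal C$ goes from at least $2\eta$ down to $\eta$. On these intervals $dX=dW$. Since $X$ spends zero time on the boundary, the sums converge in $L^2$ to $W$ as $\eta\to0$. This determines $W$ and $Y$. In (P), we also have
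$$(n_i\cdot d_i)\,dL^i=\mathbf 1_{\{X\in F_i^\circ\}}\,n_i\cdot dY.$$
So the law of $Z$ is unique. Step 2, applied to solutions, now gives continuity in the starting point. ∎

We can now return to the polyhedron.

**Theorem 8 (Existence and uniqueness).**

(a) *Under A1, an RBM exists from every point of $G$ if and only if $\alpha_F<2$ for every face $F$.*

(b) *A proper SRBM exists from every point of $G$ if and only if $\alpha_F<1$ for every face of codimension at least two.*

*In either case the solution is unique in law, strong Markov, and weakly continuous in its starting point.*

*Proof.* For a facet, $\mathcal C_F$ is a half-line. It is regular in (P) by Skorokhod's lemma. It is regular in (R) by Theorem 7, since its exponent is $1$.

If all the stated inequalities hold, induction with Theorem 7 shows that every $\mathcal C_F$ is regular. Lemma 3(f) then applies.

Otherwise, take a face $F$ of least codimension at which the inequality fails. A solution from a point of $\operatorname{ri}F$, stopped on leaving a small ball, projects to a solution from the vertex of $\mathcal C_F$. This contradicts Theorem 7. ∎

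## 3 SRBM in a General Polyhedron

An SRBM may push in several directions at once when it is on a face $F$. The possible pushes form the cone
$$K_F=\Big\{\sum_{i\in I(F)}a_id_i:\ a_i\ge0\Big\}.$$
In this section A1 is not assumed, and the exponents are those of Problem (P).

**Theorem 9 (SRBM).** *An SRBM exists from every point of $G$, and the law of $X$ is unique, if and only if every face $F$ of codimension at least two satisfies both of the following conditions:*

(i) $\alpha_F<1$;

(ii) $\alpha_F=0$ *or* $K_F\cap V_F=\{0\}$.

*In that case $X$ has the law of the proper SRBM.*

*Proof.* Call a face *good* if it is a facet or satisfies (i) and (ii).

**Step 1: Sufficiency.** Suppose that $F$ has codimension at least two, and that $F$ and all faces containing it are good. We claim that every SRBM, possibly stopped, satisfies
$$\int_0^t\mathbf 1_{\{X\in\operatorname{ri}F\}}\,dY=0.\tag{3.1}$$

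We use induction on the codimension. It suffices to work while $X$ stays in a small ball centered at a point $z\in\operatorname{ri}F$. Put $X'=\pi_F(X-z)$. By the induction hypothesis, away from $F$ we may replace $dL^i$ by $\mathbf 1_{\{X\in F_i^\circ\}}dL^i$ without changing $Y$. Hence $X'$ is a continuous extension in $\mathcal C_F$.

Suppose first that $\alpha_F=0$. The process $X'$ is away from $0$ at almost every time, and it cannot return to $0$ by Proposition 4(b). It can therefore be at $0$ only at the initial time. Since $L$ is continuous, (3.1) follows.

Suppose next that $0<\alpha_F<1$, and let $J_\varepsilon=\bigcup_j[\gamma_{j-1},\sigma_j]$. Over each of these intervals, or its part before $t$, the increment of $X'$ has norm at most $\varepsilon$. Lemma 6(a) gives
$$\mathbb E\Big|\int_0^t\mathbf 1_{J_\varepsilon}\,dX'\Big|\le\varepsilon\big(1+\mathbb E\,H_\varepsilon(t)\big)\longrightarrow0.$$
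Also $\mathbf 1_{J_\varepsilon}\to\mathbf 1_{\{X'=0\}}$ pointwise. Dominated convergence for stochastic integrals yields $\int_0^t\mathbf 1_{\{X'=0\}}dX'=0$. The Brownian part of this integral vanishes, because no time is spent at $0$. The left side of (3.1) therefore lies in $V_F$. It also lies in $K_F$, so it is zero by (ii).

If all faces are good, (3.1) shows that every SRBM can be written as a proper one. Theorem 8(b) then gives existence and uniqueness.

**Step 2: Necessity of (i).** Let $F$ be a face of least codimension that is not good, and suppose that $\alpha_F\ge1$. Take an SRBM from $z\in\operatorname{ri}F$, stopped on leaving a small ball. By Step 1 for the faces strictly containing $F$, its projection is a continuous extension with finite total pushing. Lemma 6(b), with $\kappa=1$, says that it stays on $F$. This is impossible, so no SRBM starts from $z$.

**Step 3: Necessity of (ii).** Let $F$ again be a face of least codimension that is not good. Suppose now that $0<\alpha_F<1$ and
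$$v=\sum_{i\in I(F)}a_id_i\in V_F\setminus\{0\},\qquad a_i\ge0.$$
By Theorem 7 and Lemma 2, there is a proper SRBM $X$ on $T_F$ from $0$. Its projection $X'$ is a continuous strong Markov process.

The time $\inf\{t>0:X'_t=0\}$ is finite by Proposition 4(b). Its law is invariant under scaling, so it equals $0$. The vertex is thus regular for itself and has a local time $\ell$ [5, Chapter V, §3]. This process is continuous and nondecreasing, grows only when $X'=0$, and is positive for $t>0$.

The process $X+v\ell$, with pushing processes $L^i+a_i\ell$, is another SRBM on $T_F$. As in the proof of Theorem 7, the path of an SRBM determines its $Y$. The integral of $dY$ over the times spent in $V_F$ is $0$ for $X$ and $v\ell$ for $X+v\ell$. The two laws therefore differ, even when the processes are stopped on leaving a small ball.

Translate both stopped processes to a point of $\operatorname{ri}F$. If SRBMs exist from all points of $G$, continue both by a universally measurable selection of SRBM laws. Such a selection exists by the Jankov–von Neumann theorem, since the laws of solutions $(X,W,L)$ form a Borel set. This gives two different SRBM laws from the same point. ∎

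**Remark 9.1.** Step 3 also explains the direct sum in A1. If a face that is reached admits a nonzero push parallel to itself, that push can be added to the solution.

## 4 Relation between the RBM and the SRBM

Assume A1, and suppose that the cones of the faces strictly containing $F$ are regular for both problems. A proper SRBM is an RBM, so the two problems have the same laws away from the vertex of $\mathcal C_F$. They therefore have the same exponent at $F$.

**Corollary 10.** *Assume A1, and that the RBM exists from every point. It is an SRBM from every point if and only if $\alpha_F<1$ for every face of codimension at least two.*

*Proof.* If these exponents are below $1$, induction shows that they are also the exponents of (P). The proper SRBM then exists, and it is the RBM by uniqueness.

Conversely, suppose that the RBM is an SRBM from every point. Every SRBM is an RBM, so the SRBM is unique in law. Theorem 9 applies. ∎

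Dai and Williams [7] assume two conditions at each face. The second is:

**(S.b)** Some combination $n=\sum_{i\in I(F)}c_in_i$, with all $c_i>0$, satisfies $n\cdot d_j>0$ for every $j\in I(F)$.

**Corollary 11.** *If (S.b) holds at $F$ and at all faces containing $F$, then these faces are good, for every covariance.*

*Proof.* Use induction on the codimension $k\ge2$. For small $\eta>0$, the function $\psi(x)=n\cdot x+\eta|x|$ is positive on $\mathcal C_F\setminus\{0\}$ and has positive derivatives along the reflection directions. Also $\Delta\psi=\eta(k-1)/|x|>0$. By compactness and homogeneity,
$$\Delta\psi^\beta=\beta\psi^{\beta-1}\Big(\Delta\psi-(1-\beta)\frac{|\nabla\psi|^2}{\psi}\Big)\ge0$$
for some $\beta<1$. Theorem 5 gives $\alpha_F<1$. The vector $n$ is orthogonal to $V_F$ and positive on $K_F\setminus\{0\}$, which gives (ii). ∎

Theorem 9 therefore contains the existence and uniqueness theorem of [7].

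## 5 Discussions

We now allow a general covariance $\Gamma$, so that $\Delta\psi$ is replaced by $\operatorname{tr}(\Gamma D^2\psi)$ in Theorem 5.

Consider a pointed cone that satisfies (S.b) at every face other than the vertex. Suppose that $q(x)=x^\top Mx$, with $M$ symmetric, is positive away from the vertex and satisfies $d_i\cdot\nabla q=0$ on $F_i$. Then
$$\operatorname{tr}(\Gamma D^2q^{\beta/2})=\beta q^{\beta/2-1}\Big(\operatorname{tr}(M\Gamma)-(2-\beta)\frac{x^\top M\Gamma Mx}{q(x)}\Big).$$
Let $m_-$ and $m_+$ be the minimum and maximum of the last quotient on the cone. Both are positive. Theorem 5 gives two conclusions about the exponent $\alpha$ of the vertex. If $\operatorname{tr}(M\Gamma)\le0$, then $\alpha\ge2$. If $\operatorname{tr}(M\Gamma)>0$, then
$$2-\frac{\operatorname{tr}(M\Gamma)}{m_-}\le\alpha\le\max\Big\{0,\ 2-\frac{\operatorname{tr}(M\Gamma)}{m_+}\Big\}<2.\tag{5.1}$$

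### 5.1 With Varying Covariance

Let $\mathcal C=\{|x_1|\le x_3,\ |x_2|\le x_3\}$, with directions
$$(\mp1,0,-\tfrac14)\ \text{ on }\{x_1=\pm x_3\},\qquad(0,\mp1,1)\ \text{ on }\{x_2=\pm x_3\}.$$
Condition (S.b) holds at the edge $x_1=x_2=x_3$, with $n=(-1,-1,2)$. By symmetry it holds at the other edges. It fails at the vertex, because the first two directions sum to $(0,0,-\frac12)$.

Take $q=x_3^2+x_2^2-\frac14x_1^2$.

- For $\Gamma=\mathrm{Id}$, we have $\operatorname{tr}(M\Gamma)=\frac74$ and $m_+=\frac{17}{12}$. Hence $\alpha\le\frac{13}{17}$. Since $V_F=\{0\}$ at the vertex, Theorem 9 shows that the SRBM exists and is unique.
- For $\Gamma=\operatorname{diag}(8,1,1)$, the trace is $0$, so $\alpha\ge2$. No SRBM, and no RBM, starts from the vertex.

Thus the condition of Dai and Williams is not necessary. Moreover, in contrast with simple polyhedra, existence of an SRBM is not determined by the polyhedron and the directions.

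### 5.2 Multiple SRBMs

Let $G=\mathcal C\times\mathbb R$, with the same cone $\mathcal C$ and $\Gamma=\mathrm{Id}$. Take the directions
$$(\mp1,0,0,1)\ \text{ on }\{x_1=\pm x_3\},\qquad(0,\mp1,\tfrac12,0)\ \text{ on }\{x_2=\pm x_3\}.$$
Condition (S.b) holds as before at every face except $F=\{0\}\times\mathbb R$. For $q=x_3^2+\frac12x_2^2$, the trace is $\frac32$, $m_-=\frac56$ and $m_+=1$. Hence $\frac15\le\alpha_F\le\frac12$, and a proper SRBM exists from every point.

However, the first two directions sum to $(0,0,0,2)\in V_F$. By Theorem 9, the SRBM is not unique in law.

### 5.3 Explicit Criteria in Dimension $N$

**The orthant.** Let $G=\mathbb R_+^N$ with $N\ge3$. Let the $d_i$ be the columns of
$$R=(1+\theta)\,\mathrm{Id}-\theta\mathbf 1\mathbf 1^\top,\qquad\frac1{N-1}<\theta<\frac1{N-2}.$$
No principal minor vanishes. Proper principal submatrices have positive column sums, so (S.b) holds away from the origin.

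The matrix $M=-R^{-1}$ has positive entries, and $d_i\cdot\nabla q=-2x_i$ vanishes on $F_i$. Theorem 8 and (5.1) give
$$\text{the RBM exists from every point}\iff\operatorname{tr}(R^{-1}\Gamma)<0.$$
This holds, for instance, when $\Gamma=\mathrm{Id}$. The function $\psi=\sum_ix_i$ shows that $\alpha\ge1$, so the RBM from the origin is never an SRBM.

**The follower polyhedron.** In the model of [8] with interaction strength $\rho$, player $i$ pushes along $\pm e_i$ to keep $|x_i-\rho\bar x|\le c$, where $\bar x$ is the average position and $\Gamma=\mathrm{Id}$. Let $1<\rho<N/(N-1)$, and center coordinates at the corner where all $N$ lower constraints bind. The other faces through this corner satisfy (S.b), with all $c_i=1$.

Put $z_i=x_i-\rho\bar x\ge0$ and
$$q=\frac\rho N\Big(\sum_ix_i\Big)^2-|x|^2=\frac{\rho}{N(\rho-1)}\Big(\sum_iz_i\Big)^2-|z|^2.$$
This is positive away from the corner, and $\partial_iq=-2z_i$. Since $\operatorname{tr}M=\rho-N<0$, the exponent is at least $2$. Reflection cannot be continued from this corner in either sense.

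## Appendix A: Proof of Lemma 3

For $z\in U$, a *chart* is a small open ball centered at $z$, whose closure meets $G$ inside $U$, and on which $G$ coincides with $z+T_F$. Here $z\in\operatorname{ri}F$; at an interior point we use $\mathbb R^N$ instead. By Lemma 2 this model is regular. Denote its laws by $\mathbb P^z_x$.

**(a) and (b).** Definition 1 consists of a martingale property and pathwise conditions that are local in time. It is therefore preserved by conditioning and concatenation at stopping times. A solution stopped on leaving a chart, and continued by $\mathbb P^z$, is a solution on $z+T_F$. It has law $\mathbb P^z_x$.

For $x$ in a compact set, the laws $\mathbb P^z_x$ form a tight family. This gives the estimate in (b) inside a chart. Cover $U$ by a locally finite family of charts whose half-size balls still cover $U$, and change charts at exit times. The changes cannot accumulate in a compact subset of $U$. This is the localization procedure of [16, §6.6], and it proves (a) and (b).

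**(c).** Fix $z\in K$ and a chart contained in $O$. Under $\mathbb P^z_z$, the process stays in the chart for a positive time and spends zero time on the boundary. Hence there are $t$, $M$, and an open ball $B'$ with closure in $O\cap\operatorname{int}G$, for which the following event has positive probability:
$$\{X\text{ stays in the chart on }[0,t],\ X_t\in B',\ \text{each }A_t<M\}.$$
This event is open in path space, so its probability is bounded below for starting points near $z$. From $B'$, a Brownian motion reaches $B$ inside $O\cap\operatorname{int}G$ in bounded time with probability bounded below. A finite cover of $K$ completes the argument.

**(d).** In $O\cap\operatorname{int}G$, the functions in question are classically harmonic. They are therefore uniformly Lipschitz on compact subsets.

Fix $z\in O$, a chart whose closure meets $G$ inside $O$, and $\eta>0$. Choose $t$ so small that, from points near $z$, the chart is left before $t$ with probability less than $\eta$. We may also arrange that $X_t$ is almost surely an interior point under $\mathbb P_z^z$, since this holds for almost every $t$.

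Choose a continuous cutoff $0\le\chi\le1$, compactly supported in the intersection of the chart with $\operatorname{int}G$, such that $\mathbb E^z_z\chi(X_t)>1-2\eta$. For $x$ near $z$,
$$\big|h(x)-\mathbb E^z_x[(\chi h)(X_t)]\big|\le4\eta.$$
The functions $\chi h$ are bounded and equicontinuous. Weak continuity of $\mathbb P^z_x$ thus gives convergence of these expectations as $x\to z$, uniformly in $h$.

**(e).** Fix a chart and times $s<t$. Let $\Phi$ be a bounded continuous function of $X_s$ and of the increments of $Z$ on $[s,t]$. Suppose that $\Phi$ vanishes unless $X$ stays in a fixed compact subset of the chart. Then
$$\mathbb E\,\Phi(Z^n)=\mathbb E\big[\mathbb E^z_{X^n_s}\Phi\big].$$
The inner expectation is continuous in its starting point, so the identity passes to the limit. Such functions determine the law on the set of paths that stay in the chart during $[s,t]$. On this set, the limit therefore satisfies the pathwise conditions almost surely. Countably many charts and rational intervals suffice.

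**(f).** Normalize $|n_i|=1$. For nonempty $J\subset I$ and $x\in G$, put $m_J(x)=\max_{i\in J}(n_i\cdot x-b_i)$.

If the facets indexed by $J$ have no common point, then $\inf_Gm_J>0$, because a linear program that is bounded below attains its infimum. Otherwise, Hoffman's bound [9] gives
$$\operatorname{dist}\Big(x,\bigcap_{i\in J}F_i\Big)\le Cm_J(x).$$

Consequently, there is $r>0$ such that every ball $B(x,r)$ with $x\in G$ is of one of two types. Either it lies inside $G$, or $G$ coincides on it with a translate of $T_F$, for a face $F$ within distance $Cr$ of $x$. By translation invariance along $V_F$, estimate (b) holds uniformly over $G$.

The successive exit times from balls of radius $r$ therefore tend to infinity, and $\zeta=\infty$. If $x_n\to x$, the uniform estimate and Aldous's criterion give tightness of $\mathbb P_{x_n}$. Part (e) and uniqueness identify the limit as $\mathbb P_x$. ∎

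## Appendix B: Proof of Proposition 4

Let $T_0=0$, and let $T_{j+1}$ be the first time after $T_j$ at which the radius has doubled or halved. Put
$$S_j=\log_2|X_{T_j}|,\qquad\Theta_j=X_{T_j}/|X_{T_j}|.$$

**Step 1: One step of the chain.** Apply Lemma 3(c) to the annulus $K=\{\frac12\le|x|\le2\}$ and a ball $B$ outside $K$. From every point of $K$, with probability at least $c$, the process leaves $K$ before $A$ grows by $M$. Restarting each time $A$ has grown by $M$ gives an exponential tail for $A_{T_1}$, uniformly over starting points in $\Sigma$.

The mean of $A_{T_1}$ is also bounded below. For time, this follows from Lemma 3(b). For the pushing process, use Lemma 3(c) to reach a small ball near a point of $F_i^\circ\cap\Sigma$. There the process is a reflected Brownian motion in a half-space, and it accumulates a fixed positive amount of pushing with probability bounded below.

By scaling,
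$$\mathbb E_xA_{T_1}\asymp|x|^\kappa.\tag{B.1}$$
In particular, every $T_j$ is finite and $\zeta=\lim_jT_j$.

**Step 2: Two compact operators.** For $y\in\Sigma$, define
$$\Pi f(y)=\mathbb E_yf(\Theta_1),\qquad Qf(y)=\mathbb E_y[f(X_{\tau_2}/2);\ \tau_2<\zeta].$$
Both are restrictions of harmonic functions on $\{\frac12<|x|<2\}$. By Lemma 3(d), both operators map bounded Borel functions into $C(\Sigma)$ and are compact on $C(\Sigma)$.

A nonzero continuous $f\ge0$ is positive on some open part of $\Sigma\cap\operatorname{int}\mathcal C$. Lemma 3(c) then shows that $\Pi f$ and $Qf$ are strictly positive. It also shows that each step of $S_j$ goes up, and goes down, with conditional probability at least some $c_0>0$.

We use the Krein–Rutman theorem in the following form. If a compact operator on $C(\Sigma)$ maps nonzero nonnegative functions to strictly positive functions, then its spectral radius is a positive, algebraically simple eigenvalue. The rest of the spectrum has smaller modulus. The corresponding eigenfunction is strictly positive, and the corresponding eigenmeasure is positive with full support.

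Write the spectral radius of $Q$ as $2^{-\alpha}\le1$. Let $\nu$ be its probability eigenmeasure, and let $\varphi$ be its eigenfunction with $\nu(\varphi)=1$. By scaling and the Markov property, the expectation in (2.1) is $Q^nf(y)$. This proves (a).

**Step 3: Visits to a level.** The operator $\Pi$ is Markov and has a spectral gap. Let $g(y)=\mathbb E_y[S_1-S_0]$, which is continuous by Lemma 3(d), and let $m$ be its stationary mean. The series $\chi=\sum_{n\ge0}\Pi^n(g-m)$ converges uniformly. The process
$$S_j+\chi(\Theta_j)-jm$$
is a martingale with bounded increments.

We claim that the expected number of visits of $S_j$ to a level $l$, before it reaches $l+n$, is at most $Cn$ for $n\ge1$. It suffices to show that each visit is the last such visit with conditional probability at least $c/n$. Fix a large integer $p>2\|\chi\|_\infty+1$.

- Suppose that $m\ge0$. With probability at least $c_0^p$, the next $p$ steps go up. If $n>p$, apply optional stopping to the submartingale $S_j+\chi(\Theta_j)$. From $l+p$, the chain reaches $l+n$ before $l$ with probability at least $(p-2\|\chi\|_\infty)/n\ge1/n$.
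- Suppose that $m<0$. With probability at least $c_0^p$, the next $p$ steps go down. A later rise of $p$ levels in $j$ steps requires a martingale increment of at least $p-2\|\chi\|_\infty+j|m|$. Summing Azuma's inequality over $j$ shows that this has probability at most $\frac12$ when $p$ is large.

This proves the claim.

**Step 4: Conclusion.** A step that meets $\{|X|\le\delta\}$ starts at a radius $s\le2\delta$. By (B.1) and Step 3, the steps begun at radius $s\le R$ before $\tau_R$ contribute at most $Cs^\kappa(1+\log(R/s))$ to the mean of $A$. Summing over the geometric sequence of possible radii gives (2.3).

From radius $s$, the mean of $A$ up to $\tau_{2s}\wedge\zeta$ is at most $Cs^\kappa$ by (2.3), and at least $cs^\kappa$ by (B.1). Decomposing at the successive doubling times and using (2.2) gives (2.4).

It remains to prove (b). Suppose that some radius $R>|X_0|$ is not reached before $\zeta$. By Step 3, every lower level is visited finitely often, so $X_t\to0$ as $t\uparrow\zeta$. By (2.3), both $\zeta$ and, in (P), $L_\zeta$ are finite. Thus $Z$ extends continuously to $\zeta$.

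On the event that every large radius is reached, $\zeta=\infty$. Indeed, for $|x|\le R/2$, scaling and Lemma 3(b) give
$$\mathbb P_x(\tau_R\le t,\ \tau_R<\zeta)\le\sup_{y\in\Sigma}\mathbb P_y(T_1\le4t/R^2)\longrightarrow0\qquad(R\to\infty).$$

If $\alpha>0$, (2.2) shows that the first alternative holds almost surely. If $\alpha=0$, then $\nu(1-Q1)=0$. The function $1-Q1$ is continuous and nonnegative, and $\nu$ has full support, so $Q1=1$. Every doubling is then completed, and the second alternative holds almost surely. ∎
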